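\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\PP}{\mathbf{P}}

\title{\bf Cycles of Virasoro algebras, rationality and Haagerup--Izumi modular data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We apply the diagonal construction of full field algebras in a purely chiral setting. A Virasoro algebra with irrational parameter has two families of degenerate modules. We arrange finitely many such algebras in a cycle and glue the second family of each to the first family of the next. This attaches a vertex operator algebra to every conjugacy class of trace greater than $2$ in $SL_2(\Z)$. We prove that all these algebras are strongly rational, and we determine their simple modules, characters and modular data. They give infinite series of non-unitary realizations of modular data of Haagerup--Izumi type. The cycles of length one give the parabolic $W$-algebras of central charge $1-24k$.
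\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In \cite{K}, Kong identified the conformal full field algebras over $V^L\otimes V^R$ with commutative algebras in a category of modules in which the braiding of the right factor is reversed. He obtained the diagonal theory $\bigoplus_a W^a\otimes (W^a)'$ of \cite{HK} as a Frobenius algebra in this category. The construction works because the monodromies of the two halves cancel. This does not require the second half to be antiholomorphic, or the categories to be finite. We use the construction for a problem not considered in \cite{K}, namely to find new strongly rational vertex operator algebras.

Most known examples come from lattices and affine Lie algebras by orbifolds, cosets, extensions and Hamiltonian reduction. The main test of what lies beyond has been the modular data of the Haagerup subfactor. Evans and Gannon \cite{EG} placed these data in an infinite series, built from two abelian groups whose orders differ by $4$, and asked for vertex operator algebras realizing them. Grossman and Izumi \cite{GI} enlarged the series. The Haagerup case itself was realized very recently \cite{Hu,DJX,Ar}. Gang and Kim \cite{GK} found a non-unitary series of the same kind in three-dimensional gauge theory, and Gang, Kim and Lee \cite{GKL} proposed that it belongs to rational conformal field theories. To our knowledge, no infinite series of this type has been realized by algebras proved to be strongly rational.

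An older problem is closely related. Flohr \cite{Fl} studied the parabolic algebras $W(2,3k)$ and $W(2,8k)$ of central charge $1-24k$. He computed their characters and fusion rules and argued, in the language of physics, that they are rational. For a few small $k$ they are minimal models. For general $k$ we know of no proof of $C_2$-cofiniteness or complete reducibility. Their effective central charge is $1$, but they lie outside the recent classifications at $c=1$ \cite{CGG,GR}.

We treat both problems together. Fix integers $n_i\ge 2$, $i\in\Z/s\Z$, not all equal to $2$. Let $t_i>1$ be the solution of
\begin{equation}\label{cf}
t_i+t_{i-1}^{-1}=n_i ,
\end{equation}
and put
\[
\gamma=\begin{pmatrix}n_s&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}n_1&-1\\1&0\end{pmatrix},\qquad
\xi=t_1\cdots t_s,\qquad N=\operatorname{tr}\gamma=\xi+\xi^{-1}.
\]
The $t_i$ are periodic continued fractions, hence irrational, and $\xi>1$ is a quadratic unit. Every conjugacy class of trace $N>2$ in $SL_2(\Z)$ contains such a $\gamma$ \cite{Hi}. Let $L_t(a,b)$ be the irreducible Virasoro module with Kac labels $(a,b)$ at central charge $13-6(t+t^{-1})$.

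\begin{thm}\label{main}
The space
\[
V=\bigoplus_{m_1,\dots,m_s\ge1\ \mathrm{odd}} L_{t_1}(m_1,m_2)\otimes L_{t_2}(m_2,m_3)\otimes\cdots\otimes L_{t_s}(m_s,m_1)
\]
has a structure of strongly rational vertex operator algebra, of central charge $13s-6\sum n_i$ and effective central charge $s$. It has exactly $2^s(N+1)$ simple modules. Their characters and modular data are given by Theorem \ref{data}.
\end{thm}

For $s=1$ and $n_1=4k+2$, this is Flohr's $W(2,8k)$, and its modular data have the form found in \cite{GK}. The cycle $(2,\dots,2,r+2)$ of odd length $r$ gives the groups $(\Z/r)^2$ and $\Z/(r^2+4)$ of the series in \cite{EG}. Our algebras are not unitary, so the unitary form of the question of Evans and Gannon is not settled here.

The algebra $V$ is an infinite sum of modules for algebras which are far from rational. Its finiteness comes from closing the cycle. Each gluing forces an invariant of one Virasoro factor to be a fixed multiple of the same invariant of the next. After a full turn the multiple is $\xi^{\pm2}\neq1$, so the invariant vanishes.

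Gluing Virasoro and affine algebras along braid-reversed categories goes back to \cite{FS,BFL,CG}, and the general theory is in \cite{CKM2}. The new points here are the closed cycle and the proof of rationality. The latter relies on a recent theorem of McRae \cite[Theorem 4.5]{M2}.

\begin{thm}\label{McRae}
Let $V$ be a simple, $\Z_{\geq0}$-graded, self-contragredient, $C_2$-cofinite vertex operator algebra. Then its grading-restricted generalized modules form a modular tensor category, not necessarily semisimple.
\end{thm}

In such a category the following hold \cite{EO,ENO}. Projective objects are injective. The projective cover of a simple object $X$ has socle $X$. The unit has no self-extension. If the unit is projective, the category is semisimple.

The paper is arranged as follows. In Section 1 we construct $V$. In Section 2 we prove that it is $C_2$-cofinite, and in Section 3 that it is rational. In Section 4 we compute the modular data. A calculation needed only for $s=1$ is placed in the appendix.

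Notation: strongly rational means simple, of CFT type, self-contragredient, $C_2$-cofinite and rational. Modules are grading-restricted generalized modules. We write $e_i$ for the standard basis of $\R^s$, $\ee=(1,\dots,1)$, $|P|^2=\sum P_j^2$ and $Q[x]=x^TQx$.

\section{Construction}

In this section, we construct a vertex algebra $A$ by the diagonal construction and define $V$ inside it. The algebra $A$ contains an auxiliary lattice, which allows us to use the even Kac labels as well.

\subsection{Virasoro modules}

Let $t>0$ be irrational. We write a lowest weight as $h=P^2-\frac14(t+t^{-1}-2)$ and call $P$, which is defined up to sign, its \emph{momentum}. Put $P_{a,b}=\frac12(a\sqrt t-b/\sqrt t)$. We need four known facts. For the first three see \cite{IK}, and for the last see \cite{CJORY}.

\begin{enumerate}
\item[(V1)] The Verma module $M(P)$ is irreducible unless $P=\pm P_{a,b}$ with integers $a,b\ge1$. In that case it has the irreducible submodule $M(P_{a,-b})$, with quotient $L_t(a,b)$, and we call the two momenta \emph{linked}. Every module is a direct sum of finite length components, one for each linkage class.
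\item[(V2)] The lowest weight vectors of $L_t(1,1)$, $L_t(2,1)$ and $L_t(1,2)$ are killed by $L(-1)$, $L(-1)^2-tL(-2)$ and $L(-1)^2-t^{-1}L(-2)$ respectively. For $L_t(2,2)$ see (\ref{null22}).
\item[(V3)] Suppose there is a nonzero intertwining operator of type $\binom{W_2}{L_t(a,b)\,W_1}$, with $W_1,W_2$ irreducible of momenta $P_1,P_2$. Then $\pm P_2=P_1+P_{a',b'}$ for some $a'\equiv a-1$ and $b'\equiv b-1 \pmod 2$.
\item[(V4)] The $L_t(a,b)$ are $C_1$-cofinite. Their finite direct sums form a rigid vertex tensor category, with the fusion rules of $\mathfrak{sl}_2$ in each label.
\end{enumerate}

Let $U=\bigotimes_j L_{t_j}(1,1)$, with Virasoro vectors $\omega_j$ and modes $L^{(j)}(n)$. An irreducible $U$-module has a momentum $P=(P_1,\dots,P_s)$, defined up to the signs of its coordinates. For $\epsilon\in\{\pm1\}^s$, define a linear map $\pi_\epsilon$ and a symmetric matrix $Q_\epsilon$ by
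\[
\pi_\epsilon(x)_j=\tfrac12\big(x_j\sqrt{t_j}-\epsilon_jx_{j+1}/\sqrt{t_j}\big),\qquad Q_\epsilon[x]=4|\pi_\epsilon(x)|^2 .
\]
With $P=\pi_\epsilon(x)$, equation (\ref{cf}) gives
\begin{equation}\label{Qx}
(Q_\epsilon x)_i=n_ix_i-\epsilon_{i-1}x_{i-1}-\epsilon_ix_{i+1}=2\sqrt{t_i}\,P_i-2\epsilon_{i-1}P_{i-1}/\sqrt{t_{i-1}} .
\end{equation}
Put $\sigma=\prod\epsilon_j$. Then $\det(2\pi_\epsilon)=\xi^{1/2}-\sigma\xi^{-1/2}$. So $Q_\epsilon$ is integral and positive definite, with determinant $N-2\sigma$. We write $Q$ when all the signs are $+1$.

For $m\in\Z_{\ge1}^s$ let $U_m=\bigotimes_jL_{t_j}(m_j,m_{j+1})$. Its lowest weight vector $v_m$ has weight
\begin{equation}\label{hm}
h(m)=\tfrac14\big(Q[m]-Q[\ee]\big)=\tfrac14Q[m-\ee]+\tfrac12\sum_i(n_i-2)(m_i-1).
\end{equation}
Put $\psi_i=v_{\ee+e_i}$ and $h_i=h(\ee+e_i)$. Then
\begin{equation}\label{kappa}
\kappa_i(m):=h(m+e_i)-h(m)-h_i=\tfrac12\big(Q(m-\ee)\big)_i .
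\end{equation}

\subsection{The diagonal algebra of a cycle}

Fix a large integer $C$. Choose a basis $\alpha_j,\beta_j$ of Euclidean $\R^{2s}$ with
\[
(\alpha_j,\alpha_j)=2C-\tfrac{n_j}2,\qquad(\beta_j,\beta_j)=2C,\qquad(\alpha_j,\beta_j)=\tfrac12,
\]
all other products being zero. The vectors $2\alpha_j,2\beta_j$ span an even lattice $\Lambda$, and $\alpha_j,\beta_j\in\Lambda^*$. Put $\mu_i=\alpha_i+\beta_{i-1}$ and
\[
A=\bigoplus_{m\in\Z_{\ge1}^s}A_m,\qquad A_m=U_m\otimes V_{\Lambda+\sum(m_i-1)\mu_i}.
\]
The vectors $\psi_i^\pm=\psi_i\otimes e^{\pm\mu_i}$ have weight $\Delta_i=\frac{n_i}2-1+2C$.

\begin{prop}\label{A}
The space $A$ is a simple $\frac12\Z$-graded vertex algebra extending $U\otimes V_\Lambda$. For $v_m\otimes e^\nu\in A_m$, the series $Y(\psi_i^\pm,z)(v_m\otimes e^\nu)$ has components only in $A_{m+e_i}$ and $A_{m-e_i}$. The first component is a nonzero multiple of
\begin{equation}\label{up}
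z^{\kappa_i(m)\pm(\mu_i,\nu)}\big(v_{m+e_i}\otimes e^{\nu\pm\mu_i}+O(z)\big).
\end{equation}
Moreover, $Y(\psi_i^+,z)\psi_i^-$ is a nonzero multiple of $z^{-2\Delta_i}(\one+O(z))$.
\end{prop}

\begin{proof}
Consider the $U\otimes V_\Lambda$-modules
\[
X_j=L_{t_j}(2,1)\otimes V_{\Lambda+\alpha_j},\qquad Y_j=L_{t_j}(1,2)\otimes V_{\Lambda+\beta_j},
\]
with the vacuum module in the other Virasoro factors. Each generates a category with the fusion rules of $\mathfrak{sl}_2$. These $2s$ categories centralize one another. This is clear except for the pairs $X_j,Y_j$. For such a pair, the Virasoro monodromy $-1$ cancels against $e^{2\pi i(\alpha_j,\beta_j)}=-1$.

A rigid braided category with these fusion rules is a Temperley--Lieb category \cite{KW}. It is determined by the eigenvalue $b$ of the braiding on the nontrivial summand of the square of the generator. Indeed, the braiding is $b+b^{-1}e$, where $e$ is the cup-cap, and the loop value is $-b^2-b^{-2}$. Reversing the braiding inverts $b$. Skew symmetry applied to lowest weight vectors gives
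\[
b(X_i)=e^{\pi i(t_i/2+(\alpha_i,\alpha_i))},\qquad b(Y_{i-1})=e^{\pi i(1/(2t_{i-1})+(\beta_{i-1},\beta_{i-1}))}.
\]
By (\ref{cf}), these numbers are inverse to each other. So the category generated by the $X_i$ is braid-reversed equivalent to the one generated by the $Y_{i-1}$.

We now apply the diagonal construction \cite[Section 5]{K}, in the form allowing infinitely many simple objects \cite{CKM2}. It makes $A$ a simple commutative algebra in the direct limit completion. Its multiplication $A_m\boxtimes A_{m'}\to A_{m''}$ is a sum over dual bases, so it is nonzero whenever the fusion rules allow. The twist of $A$ has square one, since $\Delta_i\in\frac12\Z$. Hence $A$ is a vertex algebra \cite{CKM1,CMY}. The remaining assertions hold because a nonzero intertwining operator among irreducible Virasoro or Fock modules is nonzero on their lowest weight vectors.
\end{proof}

Let $K=\Z^s/2\Z^s$, and for $k\in K$ put $J_k=\bigoplus_{m\equiv\ee+k}U_m$. Then
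\[
A=\bigoplus_{k\in K}J_k\otimes V_{\Lambda+\sum k_i\mu_i}
\]
is a $K$-grading. The commutant of $V_\Lambda$ in $A$ is $V:=J_0$, and $V\otimes V_\Lambda$ is the algebra of fixed points of the dual group of $K$. Hence $V$ is simple \cite{DM}. By (\ref{hm}), $h(m)$ is a positive even integer when $m\equiv\ee$ and $m\ne\ee$. So $V$ is of CFT type with $V_{(1)}=0$, and it is self-contragredient \cite{Li}.

\section{$C_2$-cofiniteness}

In this section, we show that Zhu's commutative algebra $R=A/C_2(A)$ is finite-dimensional, and then we descend to $V$. We write $B=U\otimes V_\Lambda$.

\begin{lemma}\label{fg}
$R$ is a finitely generated module over
\[
B/C_2(B)=\C[\omega_1,\dots,\omega_s]\otimes V_\Lambda/C_2(V_\Lambda).
\]
\end{lemma}

\begin{proof}
The $V_\Lambda$-modules are $C_1$-cofinite. So there is a finite set $F\subset\Lambda^*$ such that each $A_m$ is generated by its vectors $v_m\otimes e^\nu$, $\nu\in F$, under the modes $u_{n}$ with $u\in B$ and $n\le0$. These modes preserve $C_2(A)$.

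Since $Q$ is positive definite, $\max_i(Qm)_i\to\infty$ as $m\to\infty$. Take $m$ large and let $i$ attain the maximum. Then $m_i$ is large too, since $(Qm)_i\le n_im_i$. By (\ref{kappa}) and (\ref{up}), the vector $v_m\otimes e^\nu$ occurs in $Y(\psi_i^+,z)(v_{m-e_i}\otimes e^{\nu-\mu_i})$ at a positive power of $z$, for every $\nu\in F$ in the relevant coset. Therefore
\[
A_m\subset C_2(A)+A_{m-2e_i}.
\]
By induction, $R$ is the image of finitely many $A_m$. Each of them is $C_1$-cofinite over $B$, and the lemma follows by induction on the weight.
\end{proof}

\begin{prop}\label{lisse}
$R$ is finite-dimensional.
\end{prop}

\begin{proof}
Let $f:R\to\C$ be an algebra homomorphism, and put $\lambda_j=f(\omega_j)$. By Lemma \ref{fg} and the Nullstellensatz, it is enough to show that all $\lambda_j$ vanish. Note that $f$ kills the vectors of positive weight in $V_\Lambda$, because their images are nilpotent.

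Fix $i$ and put $T=A_{\ee+e_i}$. For $a,b\in T$, the series $f(Y(a,z)b)$ is a polynomial in $z^{-1}$. It is nonzero for $a=\psi_i^+$ and $b=\psi_i^-$. Let $z^d$ be the highest power occurring as $a$ and $b$ vary. Choose $b$ such that the coefficient $g(a)$ of $z^d$ is not identically zero. For $u\in B$ and $n\ge1$ we have
\begin{align*}
Y(u_{-n}a,z)b={}&\sum_{k\ge0}\tbinom{n+k-1}{k}z^ku_{-n-k}Y(a,z)b\\
&-(-1)^n\sum_{k\ge0}\tbinom{n+k-1}{k}z^{-n-k}Y(a,z)u_kb .
\end{align*}
After applying $f$, the second sum has degree less than $d$. This and the derivative property give
\[
g(u_{-n}a)=\delta_{n,1}f(u)g(a),\qquad g(L(-1)a)=0 .
\]

Let $\bar T$ be the quotient of $T$ by all vectors $u_{-n}a-\delta_{n,1}f(u)a$. It is finite-dimensional, and we have just shown that $L(-1)$ is not surjective on it. Now $\bar T$ is the tensor product of the analogous quotients for the factors of $B$, and $L(-1)$ is the sum of the translation operators of these factors. On the lattice factor the translation operator is nilpotent. In the $j$-th Virasoro factor, a leftmost $L^{(j)}(-2)$ is replaced by $\lambda_j$, and a leftmost $L^{(j)}(-k)$ with $k\ge3$ by $0$. So by (V2), the eigenvalues of $L(-1)$ on $\bar T$ are among the numbers
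\[
\pm\sqrt{t_i\lambda_i}\pm\sqrt{\lambda_{i-1}/t_{i-1}}.
\]
For $s=1$ this follows from (\ref{null22}), which reduces to
\[
\big(L(-1)^2-(n_1+2)\lambda_1\big)\big(L(-1)^2-(n_1-2)\lambda_1\big).
\]
One eigenvalue is zero, so $t_i\lambda_i=\lambda_{i-1}/t_{i-1}$ for every $i$. Going around the cycle gives $\xi^2\lambda_i=\lambda_i$, and hence $\lambda_i=0$.
\end{proof}

\begin{thm}\label{C2}
$V$ is $C_2$-cofinite, and the $J_k$ are simple currents with $J_k\boxtimes J_{k'}\cong J_{k+k'}$.
\end{thm}

\begin{proof}
Choose $\delta\in\R^{2s}$ with $(\delta,\beta_j)=0$ and $(\delta,\alpha_j)\in\{0,\frac12\}$ congruent to $\Delta_j$ modulo $\Z$. Add to the conformal vector of $A$ the derivative of the current $\delta$. The new weights are integers, and for large $C$ they are positive except on $\C\one$. So $A$ becomes a simple vertex operator algebra of CFT type, and it is $C_2$-cofinite by Proposition \ref{lisse}.

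By Miyamoto's theorem \cite{Mi}, the fixed points of a finite solvable group in such an algebra are $C_2$-cofinite. Thus $V\otimes V_\Lambda$, and hence $V$, is $C_2$-cofinite. The homogeneous components for a finite abelian group are simple currents \cite{CKLR}, which gives the second assertion.
\end{proof}

\section{Rationality}

Theorem \ref{McRae} now applies to $V$. In this section, we show that $V$ is projective as a module over itself.

\subsection{Momenta of $V$-modules}

Let $W$ be a $V$-module on which the monodromy of each $J_k$ is a scalar, necessarily $\pm1$. This holds if $W$ is indecomposable, because $J_k$ is invertible of order at most $2$. Choose $\nu_0\in\Lambda^*$ such that $e^{2\pi i(\mu_i,\nu_0)}$ is the monodromy of $J_{e_i}$ for each $i$. Then $W\otimes V_{\Lambda+\nu_0}$ induces to an $A$-module \cite{CKM1}
\[
\widehat W=\bigoplus_\nu\Omega_\nu\otimes\F_\nu .
\]
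Here $\F_\nu$ is the Fock module of charge $\nu$. Each $\Omega_\nu$ is isomorphic to some $J_k\boxtimes W$, and $\Omega_{\nu_0}=W$. The field $Y(\psi_i^\pm,z)$ is the product of a Fock vertex operator and $\Y_i^\pm(\psi_i,z)$, where $\Y_i^\pm$ is an intertwining operator for $U$ from $\Omega_\nu$ to $\Omega_{\nu\pm\mu_i}$. It has no logarithms, and its powers of $z$ lie in $(\mu_i,\nu)+\Z\subset\frac12\Z$.

A vector is \emph{singular} if all $L^{(j)}(n)$ with $n>0$ kill it. It is a \emph{singular eigenvector} if it is also a common eigenvector of the $L^{(j)}(0)$. Put
\[
\PP_j^2=L^{(j)}(0)+\tfrac14(t_j+t_j^{-1}-2),\qquad \partial_j\phi=\PP_j^2\phi-\phi\PP_j^2
\]
for a linear map $\phi$.

\begin{lemma}\label{ind}
Let $\Y$ be an intertwining operator without logarithms of type $\binom{W_2}{U_{\ee+e_i}\,W_1}$. Let $H\subset W_1$ be a finite-dimensional space of singular vectors, stable under the $L^{(j)}(0)$. Suppose that
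\[
\Y(\psi_i,z)|_H=z^\kappa(\phi_0+\phi_1z+\cdots).
\]
Then $\phi_0(H)$ consists of singular vectors, and $\sum_j\partial_j\phi_0=(\kappa+h_i)\phi_0$. If $s\ge2$, then $\partial_j\phi_0=0$ for $j\ne i-1,i$, and
\begin{equation}\label{quad}
\Big(\partial_i-\frac{t_i}4\Big)^2\phi_0=t_i\phi_0\PP_i^2,\qquad
\Big(\partial_{i-1}-\frac1{4t_{i-1}}\Big)^2\phi_0=\frac{\phi_0\PP_{i-1}^2}{t_{i-1}} .
\end{equation}
For every $s$, suppose $H$ is spanned by an eigenvector of momentum $P$ and $\phi_0\ne0$. Then $W_2$ has a singular eigenvector of momentum
\begin{equation}\label{move}
P'=P\pm\tfrac{\sqrt{t_i}}2e_i\pm\tfrac1{2\sqrt{t_{i-1}}}e_{i-1},\qquad\text{and}\quad \kappa=|P'|^2-|P|^2-h_i .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Y=\Y(\psi_i,z)$. Let $w_j$ be the $L^{(j)}(0)$-weight of $\psi_i$, and put $\theta_j=\partial_j-w_j$. The commutator formula gives
\[
\Y(L^{(j)}(-1)\psi_i,z)=z^{-1}\theta_j\Y,\qquad [L^{(j)}(n),\Y]=z^n(\partial_j+nw_j)\Y .
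\]
These identities, with the derivative property, prove all the assertions before (\ref{quad}). On $H$ we also have
\begin{align*}
\Y(L^{(j)}(-1)^2\psi_i,z)&=z^{-2}\theta_j(\theta_j-1)\Y,\\
\Y(L^{(j)}(-2)\psi_i,z)&=z^{-2}\big(\Y L^{(j)}(0)-\theta_j\Y\big)+O(z^{\kappa-1}).
\end{align*}
Substitute these in (V2), with $w_i=\frac34t_i-\frac12$ and $w_{i-1}=\frac3{4t_{i-1}}-\frac12$. The lowest order terms are (\ref{quad}). To get (\ref{move}), take a common eigenvector in the space generated from $\phi_0(H)$ by the $L^{(j)}(0)$. For $s=1$, use (\ref{pfac}) in place of (\ref{quad}).
\end{proof}

\begin{lemma}\label{order}
Let $0\ne v\in\Omega_\nu$, and suppose that $\Y_i^\pm(\psi_i,z)v=O(z^{\kappa_\pm})$. Then $\kappa_++\kappa_-\le0$. In particular, neither series is zero.
\end{lemma}

\begin{proof}
By locality, the series
\[
(z_1-z_2)^{2\Delta_i}Y(\psi_i^+,z_1)Y(\psi_i^-,z_2)(v\otimes e^\nu)
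\]
lies in $z_1^{\kappa_++(\mu_i,\nu)}z_2^{\kappa_--(\mu_i,\nu)}\widehat W[[z_1,z_2]]$. By Proposition \ref{A}, its value at $z_1=z_2$ is a nonzero multiple of $v\otimes e^\nu$.
\end{proof}

\begin{prop}\label{support}
The momenta of the $U$-composition factors of any $V$-module lie in
\[
\Sigma=\bigcup_\epsilon\pi_\epsilon(Q_\epsilon^{-1}\Z^s)\subset\R^s .
\]
\end{prop}

\begin{proof}
We may assume that the module is indecomposable. Let $v$ be a singular eigenvector of momentum $P$. By Lemma \ref{order}, the series $\Y_i^+(\psi_i,z)v$ is nonzero, and its order $\kappa$ lies in $\frac12\Z$. In (\ref{move}), the number $|P'-P|^2-h_i$ equals
\begin{equation}\label{k0}
\kappa_i^0:=\tfrac14Q_{ii}-h_i=1-\tfrac{n_i}2,
\end{equation}
or possibly $\kappa_i^0+1$ if $s=1$. Hence, for each $i$ and a suitable sign,
\begin{equation}\label{loop}
2\sqrt{t_i}\,P_i\pm2P_{i-1}/\sqrt{t_{i-1}}\in\Z .
\end{equation}
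By (\ref{Qx}), these conditions say that $P\in\Sigma$. They are preserved by linkage. Since every linkage component contains a singular eigenvector, the proposition follows.
\end{proof}

Up to the signs of its coordinates, each $P\in\Sigma$ has the form $\pi_\epsilon(x)$ with $x\in\Q_{\ge0}^s$. Since the $t_j$ are irrational, $x$ is unique. We call it the \emph{label} of $P$, and we call it \emph{integral} if $x\in\Z^s$. Linked momenta have the same label.

\subsection{The lowest weight}

By Proposition \ref{support}, all weights of $V$-modules are at least $h_{\min}=-\frac14\sum(n_i-2)$. Let $H(W)$ be the generalized eigenspace of $L(0)$ in $W$ for $h_{\min}$. It consists of singular vectors, and the operators $\PP_j^2$ are nilpotent on it. The functor $H$ is exact. We write $o(a)$ for the zero mode of $a\in V$.

\begin{lemma}\label{scalar}
Let $W$ be as in Section 3.1. Then every $o(a)$ acts on $H=H(W)$ as a scalar.
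\end{lemma}

\begin{proof}
We first show that $\PP_j^2=0$ on $H$. For $s=1$ this is done in the appendix, so let $s\ge2$. By Lemmas \ref{ind} and \ref{order}, the series $\Y_i^+(\psi_i,z)v$ has order exactly $\kappa_i^0$ for every eigenvector $v\in H$. Apply Lemma \ref{ind} to all of $H$. By (\ref{quad}), the lowest order on $H$ is also $\kappa_i^0$. Since $\kappa_i^0+h_i=\frac14(t_i+t_{i-1}^{-1})$, we have
\[
\Big(\partial_i-\frac{t_i}4\Big)\phi_0=-\Big(\partial_{i-1}-\frac1{4t_{i-1}}\Big)\phi_0 .
\]
By (\ref{quad}), $\phi_0$ therefore kills the image of $t_i\PP_i^2-\PP_{i-1}^2/t_{i-1}$. If this image were nonzero, it would contain an eigenvector, and $\phi_0$ kills no eigenvector. So $t_i\PP_i^2=\PP_{i-1}^2/t_{i-1}$ on $H$. Going around the cycle gives $\PP_j^2=0$.

The Virasoro Ward identities now give $o(U_m)|_H\subset\C\,o(v_m)|_H$. We prove that $o(v_m)|_H$ is a scalar, for $m\equiv\ee$, by induction on $\sum m_j$. The case $m=\ee$ is trivial. Otherwise $Q[m-\ee]>0$, so there is an $i$ with $m_i\ge3$ and $(Q(m-\ee))_i>0$. Write $\mu=\mu_i$ and $\nu=\nu_0$. Let $v\in H$, and let $v'\in H^*\subset W'$ satisfy $\langle v',v\rangle=0$. Consider
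\[
F(z)=\big\langle v'\otimes (e^\nu)',\,Y(\psi_i^+,z)\,Y(v_{m-e_i}\otimes e^{-\mu},1)(v\otimes e^\nu)\big\rangle .
\]
This is a rational function with no poles outside $0,1,\infty$. By Lemma \ref{ind}, its order at $0$ is at least $\kappa_i^0+(\mu,\nu)$. The same lemma, applied to $v'$ and the adjoint intertwining operator, shows that its degree at $\infty$ is at most $-2h_i-\kappa_i^0+(\mu,\nu)-(\mu,\mu)$. So if $F\ne0$, then (\ref{k0}) shows that its order at $1$ is at most
\[
-\tfrac12Q_{ii}-(\mu,\mu).
\]

Now expand $F$ at $z=1$ by associativity. The terms coming from $A_{m-2e_i}$ vanish by induction. By (\ref{up}), the terms coming from $A_m$ start with a nonzero multiple of $\langle v',o(v_m)v\rangle$, at the order
\[
\kappa_i(m-e_i)-(\mu,\mu)=\tfrac12\big(Q(m-\ee)\big)_i-\tfrac12Q_{ii}-(\mu,\mu).
\]
This exceeds the bound. So $F=0$, and $\langle v',o(v_m)v\rangle=0$ whenever $\langle v',v\rangle=0$. Hence $o(v_m)|_H$ is a scalar.
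\end{proof}

The last step of the next proof follows an argument of McRae \cite{M1}.

\begin{prop}\label{X0}
There is at most one simple $V$-module $X_0$ with $H(X_0)\ne0$. It satisfies $\dim H(X_0)=1$, and it is projective.
\end{prop}

\begin{proof}
If $H(W)\ne0$, the order of $\Y_i^+(\psi_i,z)$ on $H(W)$ shows that $(\mu_i,\nu_0)\equiv n_i/2$ modulo $\Z$. So any two such simple modules have the same monodromies, and Lemma \ref{scalar} applies to their direct sum. Their top levels are then isomorphic one-dimensional modules for Zhu's algebra. This proves the first two claims.

Let $\mathcal P$ be the projective cover of $X_0$, and take $v\in H(\mathcal P)$ with nonzero image in $X_0$. Then $v$ generates $\mathcal P$, so $H(\mathcal P)=o(V)v=\C v$. Hence $X_0$ occurs in $\mathcal P$ only once. It is both the top and the socle of $\mathcal P$, so $\mathcal P=X_0$.
\end{proof}

\subsection{Projectivity of $V$}

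\begin{prop}\label{integral}
Let $X$ be a simple $V$-module in which some integral label occurs. Then $X\cong J_k$ or $X\cong J_k\boxtimes X_0$ for some $k\in K$.
\end{prop}

\begin{proof}
Each $\Omega_\nu$ in $\widehat X$ is simple. If the label $0$ occurs in one of them, that one is $X_0$, and we are done. Assume it does not occur.

Among the singular eigenvectors of all the $\Omega_\nu$ with integral label $x$, choose $v$ with $\sum x_j$ minimal. Let $\pi_\epsilon(x)$ be its momentum, and suppose $x_i\ge1$. Of the four momenta in (\ref{move}), only $\pi_\epsilon(x\pm e_i)$ can lie in $\Sigma$, because $|x_i+1|\ne|x_i-1|$. Minimality excludes $\pi_\epsilon(x-e_i)$. So both series $\Y_i^\pm(\psi_i,z)v$ have order
\[
\kappa=\tfrac12\big((Q_\epsilon x)_i-(Q\ee)_i\big)+\tfrac14\big((Q_\epsilon)_{ii}-Q_{ii}\big)\ \ge\ \tfrac12\big(Q(x-\ee)\big)_i .
\]
By Lemma \ref{order}, $\kappa\le0$. Thus
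\begin{equation}\label{maxp}
\big(Q(x-\ee)\big)_i\le0\qquad\text{whenever }x_i\ge1 .
\end{equation}

Let $y$ be the positive part of $x-\ee$. The off-diagonal entries of $Q$ are nonpositive, so (\ref{maxp}) gives $(Qy)_i\le0$ wherever $y_i>0$. Hence $Q[y]\le0$, so $y=0$ and $x\in\{0,1\}^s$. For $x_i=1$, inequality (\ref{maxp}) reads $(1-x_{i-1})+(1-x_{i+1})\le0$. Since $x\ne0$, we get $x=\ee$. Finally, $\epsilon_i=-1$ would give $\kappa>0$. So every singular eigenvector with minimal label has momentum $\pi_{(1,\dots,1)}(\ee)$, that is, all its weights are zero.

If $L^{(j)}(-1)v$ were nonzero, it would be a singular eigenvector with label $\ee$ and $\epsilon_j=-1$, which we have just excluded. Hence $L(-1)v=0$, and $\one\mapsto v$ extends to a module map $V\to\Omega_\nu$ \cite{Li}. So $J_k\boxtimes X\cong V$ for some $k$, and $X\cong J_k$.
\end{proof}

\begin{thm}\label{rat}
$V$ is strongly rational.
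\end{thm}

\begin{proof}
Let $0\to X\to E\to V\to0$ be exact, with $X$ simple. If the label $\ee$ does not occur in $X$, then by (V1) the linkage component of $E$ with label $\ee$ maps isomorphically onto $U$. So $\one$ lifts to a vector killed by $L(-1)$, and the sequence splits.

If the label $\ee$ occurs, Proposition \ref{integral} leaves two cases. Either $X=J_k\boxtimes X_0$, which is injective by Proposition \ref{X0}, or $X=J_0=V$, which has no self-extension. The sequence splits in both cases.

Thus $V$ is projective, and the category of modules is semisimple. Since $V$ is $C_2$-cofinite, every weak module is a sum of objects of this category.
\end{proof}

\begin{rema}
Let $s=1$ and $n_1=4k+2$. The commutativity of $A$ shows that $J_1$ has self-braiding $e^{-\pi i(\mu_1,\mu_1)}=e^{2\pi ik}$, and its lowest weight is $3k$. So the simple current extension $V\oplus J_1$ is a strongly rational vertex operator algebra for $k\in\Z$, and a superalgebra for $k\in\frac12+\Z$. This is Flohr's $W(2,3k)$.
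\end{rema}

\section{Modular data}

In this section, we find all simple modules by Fourier analysis of their momenta. A similar point of view is used at $c=1$ in \cite{EL}.

For $\sigma=\pm$, write $\pi_\sigma$ and $Q_\sigma$ for the choice $\epsilon=(1,\dots,1,\sigma)$. The group $D_\sigma=Q_\sigma^{-1}\Z^s/2\Z^s$ has order $2^s(N-2\sigma)$, and its $2$-torsion subgroup is $K$. For $x\in D_\sigma$ and $\tau_j$ in the upper half plane, put $q_j=e^{2\pi i\tau_j}$ and
\[
\Theta_x^\sigma=\sum_{y\in x+2\Z^s}\ \prod_j\frac{q_j^{\pi_\sigma(y)_j^2}}{\eta(\tau_j)} .
\]
The only linear relations among these functions are $\Theta^\sigma_x=\Theta^\sigma_{-x}$, as one sees from the terms with no $y_j$ equal to zero. A basis of their span is
\begin{equation}\label{basis}
E_x^\pm=\tfrac12(\Theta_x^+\pm\Theta_x^-)\quad(x\in K),\qquad\Theta_x^\sigma\quad\big(x\in(D_\sigma\setminus K)/\pm1\big).
\end{equation}
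It has $2^s(N+1)$ elements. Let $S$ act by $\tau_j\mapsto-1/\tau_j$ for all $j$. Poisson summation gives
\begin{equation}\label{Weil}
S\Theta_x^\sigma=|D_\sigma|^{-1/2}\sum_{y\in D_\sigma}e^{\pi i\,x^TQ_\sigma y}\,\Theta_y^\sigma .
\end{equation}

For a $V$-module $X$ put $\chi_X=\operatorname{tr}_X\prod_jq_j^{L^{(j)}(0)-c_j/24}$, where $c_j$ is the central charge of $\omega_j$. It converges, because each $L^{(j)}(0)$ has real spectrum bounded below. By (V1),
\begin{equation}\label{chJ}
\chi_{J_k}=E^-_{\ee+k}.
\end{equation}
Indeed, each $\epsilon$ with product $\sigma$ arises from exactly two choices of signs of $y$ in $\Theta^\sigma$. The terms with some $y_i=0$ cancel between $\Theta^+$ and $\Theta^-$, as one sees by changing the signs of $y_{i+1},\dots,y_s$.

Let $S_{XY}$ be Zhu's matrix \cite{Z}. By \cite{H}, it is symmetric, its square is charge conjugation, and $|S_{J_k\boxtimes X,Y}|=|S_{XY}|$.

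\begin{lemma}\label{span}
For simple $X$, we have $S\chi_X=\sum_YS_{XY}\chi_Y$, and $\chi_X$ lies in the span of (\ref{basis}).
\end{lemma}

\begin{proof}
The first assertion is of the kind proved in \cite{KM}. By Zhu's recursion, the one-point function of $\bigotimes_jL^{(j)}[-2]^{k_j}\one$ on $X$ is the restriction to $\tau_1=\dots=\tau_s$ of $\prod_j\mathcal D_j\chi_X$. Here $\mathcal D_j$ is a modular differential operator in $\tau_j$ of order $k_j$, with nonzero constant leading coefficient. So Zhu's theorem shows that the two sides have the same Taylor series along the diagonal.

Expand $\chi_X$ in characters of Verma modules:
\[
\chi_X=\int\prod_j\frac{q_j^{P_j^2}}{\eta(\tau_j)}\,d\rho_X(P).
\]
Here $\rho_X$ is a signed measure on $\Sigma$, even in each coordinate. At $\tau_j=iy$ with $y\to0$, the first assertion gives $\eta^s\chi_X=O(y^{-s/2})$. A composition factor of momentum $P$ contributes at least $e^{-2\pi y|P|^2}(1-e^{-2\pi y})^s$ to this quantity. So $|\rho_X|$ has polynomial growth. The Gaussians span a dense subspace of the Schwartz functions that are even in each coordinate. Hence the Fourier transform of $\rho_X$, with kernel $2^{s/2}e^{4\pi iP\cdot P'}$, is $\sum_YS_{XY}\rho_Y$.

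By (\ref{loop}), this transform is killed by multiplication with
\[
\cos(4\pi\sqrt{t_i}P_i)-\cos(4\pi P_{i-1}/\sqrt{t_{i-1}}).
\]
So $\rho_X$ satisfies a difference equation. Write $P_j=\frac12(a_j\sqrt{t_j}-b_j/\sqrt{t_j})$ with $a_j,b_j\in\Q$. Consider the mass $w$ of $\rho_X$ as a function of $(a,b)=(a_i,b_{i-1})$, the other variables being fixed. It is supported on $b=\pm a$, and
\[
w(a+2,b)+w(a-2,b)=w(a,b+2)+w(a,b-2).
\]
At the point $(x,x+2)$ this gives $w(x+2,x+2)=w(x,x)$, unless $x=0$ or $x=-2$. The same holds on the antidiagonal. At the points $(\pm2,0)$ and $(0,\pm2)$ it gives
\[
w(2,2)=w(-2,-2),\quad w(2,-2)=w(-2,2),\quad w(0,0)=w(2,2)+w(2,-2).
\]
Therefore $w=f(a)\delta_{a,b}+g(a)\delta_{a,-b}$, for unique functions $f,g$ of period $2$.

Applying this for each $i$ in turn, we get $\rho_X=\sum_{\epsilon,x}f_\epsilon(x)\delta_{\pi_\epsilon(x)}$ with $f_\epsilon$ periodic under $2\Z^s$. Looking at points with no zero coordinate, we see that $f_\epsilon$ is supported on $Q_\epsilon^{-1}\Z^s$. Changes of sign of the $P_j$ permute the $\pi_\epsilon$ with a given product $\sigma$ transitively. The lemma follows.
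\end{proof}

\begin{thm}\label{data}
The map $X\mapsto\chi_X$ is a bijection from the simple $V$-modules onto the basis (\ref{basis}). Under it, $J_k\mapsto E^-_{\ee+k}$ and $J_k\boxtimes X_0\mapsto E_k^+$. The matrix $S$ is given by (\ref{Weil}). The module indexed by $x\in D_\sigma$ has twist $e^{\frac{\pi i}2(Q_\sigma[x]-Q[\ee])}$.
\end{thm}

\begin{proof}
For $\chi$ in the span of (\ref{basis}), let $d(\chi)$ be the coefficient of $E_0^+$ in $S\chi$. It is the mass at $P=0$ of the corresponding measure. By (\ref{Weil}),
\[
d(E_x^\pm)=d_\pm:=\tfrac12\big(|D_+|^{-1/2}\pm|D_-|^{-1/2}\big),\qquad d(\Theta_x^\sigma)=|D_\sigma|^{-1/2}.
\]
These numbers are positive, $d_+/d_-=\xi$, and the sum of their squares over the basis is $1$.

Since $d(\chi_V)=d_-\neq0$, the module $X_0$ exists. By Proposition \ref{X0}, it is self-contragredient and $S_{X,X_0}=d(\chi_X)$. This number is the leading coefficient of $\chi_X(iy,\dots,iy)$ as $y\to0$, so it is nonnegative. In particular,
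\[
d(\chi_{J_k\boxtimes X_0})=d(\chi_{X_0}),\qquad \sum_Xd(\chi_X)^2=1 .
\]

By (V3), all labels in $J_k\boxtimes X_0$ are integral and congruent to $k$ modulo $2$. So $\chi_{X_0}=E_0^++aE_0^-$ for some $a$. Here $1+a$ is the multiplicity of $U_{2\ee}$ in $X_0$, so $a$ is an integer and $a\ge-1$. Suppose $a=-1$. Then $S\chi_{X_0}=S\Theta_0^-$ has no mass at $\pi_+(\ee)$. But $S\chi_{X_0}=\sum_Xd(\chi_X)\chi_X$, and the mass of $\chi_X$ at this point counts the multiplicity of $U$ in $X$. The term $X=V$ gives a contradiction. Hence $a\ge0$. In particular, the $2^{s+1}$ modules $J_k$ and $J_k\boxtimes X_0$ are distinct.

By Proposition \ref{integral}, the other simple modules have no integral label. In a non-integral label no two consecutive coordinates are integers, by (\ref{Qx}). So the Virasoro composition factors of these modules are irreducible Verma modules. Their characters are therefore combinations of the $\Theta^\sigma_x$, $x\notin K$, with nonnegative integer coefficients. Each such $\Theta_x^\sigma$ occurs in some character, since its coefficient in $S\chi_V$ is $\pm|D_\sigma|^{-1/2}$. Thus
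\[
1=\sum_Xd(\chi_X)^2\ \ge\ 2^s\big(d_-^2+(d_++ad_-)^2\big)+\sum_{\sigma}\ \sum_{x\in(D_\sigma\setminus K)/\pm1}d(\Theta_x^\sigma)^2\ \ge\ 1 .
\]
Equality forces $a=0$. It also forces each of these $\Theta_x^\sigma$ to be the character of exactly one simple module, and leaves room for no further module.

Finally, $\chi_{J_k\boxtimes X_0}=b_+E_k^++b_-E_k^-$ with rational $b_\pm$, and $b_+d_++b_-d_-=d_+$. Since $\xi$ is irrational, $b_+=1$ and $b_-=0$. The twists are read off from the exponents of the characters.
\end{proof}

The effective central charge is $c-24h_{\min}=s$. Together with Theorems \ref{rat} and \ref{data}, this proves Theorem \ref{main}. The Frobenius--Perron dimension of $X_0$ is $d_+/d_-=\xi$. So every quadratic unit $\xi>1$ of norm $1$ is the dimension of a simple module of a strongly rational vertex operator algebra.

\begin{cor}
Let $N$ be odd, and put $G_\sigma=\Z^2/(\gamma-\sigma)\Z^2$ and $g_\sigma=|G_\sigma|=N-2\sigma$. The category of $V$-modules is the product of a pointed modular category of rank $2^s$ and a modular category $\mathcal H$ of rank $N+1$. The simple objects of $\mathcal H$ are $\one$, an object $X$, and the elements $y\in(G_\sigma\setminus0)/\pm1$ for $\sigma=\pm$. Its normalized $S$-matrix is
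\begin{gather*}
S_{\one\one}=S_{XX}=\tfrac12(g_+^{-1/2}+g_-^{-1/2}),\qquad S_{\one X}=\tfrac12(g_+^{-1/2}-g_-^{-1/2}),\\
S_{\one y}=\sigma g_\sigma^{-1/2},\qquad S_{Xy}=g_\sigma^{-1/2},\qquad S_{yy'}=2g_\sigma^{-1/2}\cos(\pi y^TQ_\sigma y'),
\end{gather*}
with zero entries between $G_+$ and $G_-$. Here $G_\sigma$ is identified with the odd part of $D_\sigma$.
\end{cor}

\begin{proof}
By (\ref{Qx}), the odd part of $D_\sigma$ is isomorphic to $\Z^s/Q_\sigma\Z^s\cong G_\sigma$, and $D_\sigma=K\oplus G_\sigma$ orthogonally. By (\ref{Weil}), the monodromy of $J_k$ and $J_{k'}$ is $(-1)^{k^TQk'}$. It is nondegenerate, because $\det Q$ is odd. So the $J_k$ generate a modular subcategory, which splits off \cite{Mu}. By (\ref{Weil}) again, its centralizer $\mathcal H$ consists of the modules whose index has component $\ee$ in $K$. The stated matrix is the corresponding submatrix of $S$, multiplied by $(-1)^{Q[\ee]}2^{s/2}$.
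\end{proof}

\begin{rema}
For the cycle $(2,\dots,2,r+2)$ of odd length $r$, we have
\[
\gamma=\begin{pmatrix}r^2+r+1&-r^2\\ r&1-r\end{pmatrix},\qquad G_+\cong(\Z/r)^2,\qquad G_-\cong\Z/(r^2+4).
\]
The matrix above then has the form of the Haagerup--Izumi matrix of \cite{EG}, with the sign of $\sqrt{r^2+4}$ reversed. The Haagerup case is $r=3$. We do not claim that $\mathcal H$ is a Galois conjugate of the Drinfeld center of a Haagerup--Izumi category, since modular data need not determine a category.
\end{rema}

\appendix
\section{The case of a single Virasoro algebra}

Here we supply the two facts used in Section 3 for $s=1$. Write $n=n_1$ and $L_k=L(k)$. The vector $\psi=\psi_1$ has weight $\frac34(n-2)$ and is killed by
\begin{equation}\label{null22}
L_{-1}^4-2nL_{-2}L_{-1}^2+(n^2-4)L_{-2}^2+(6-2n)L_{-3}L_{-1}+(6-3n)L_{-4}.
\end{equation}
Let $H$ be as in Lemma \ref{ind}, and let $h$ denote $L_0|_H$, acting on the right. For $k\ge2$, the iterate formula gives on $H$
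\[
\Y(L_{-k}b,z)=(-1)^k\big(z^{1-k}(L_{-1}-\partial_z)+(k-1)hz^{-k}\big)\Y(b,z)+\cdots .
\]
The omitted terms have relative order $z^2$ or higher. Substitute $\Y(\psi,z)=z^\kappa(\phi_0+\phi_1z+\cdots)$ in (\ref{null22}). The first two orders are
\begin{equation}\label{two}
\phi_0\,p(\kappa)=0,\qquad\phi_1\,p(\kappa+1)+L_{-1}\phi_0\,p_1(\kappa)=0,
\end{equation}
where
\begin{align*}
p(\kappa)={}&\kappa(\kappa-1)(\kappa-2)(\kappa-3)-2n\kappa(\kappa-1)(h-\kappa+2)\\
&+(n^2-4)(h-\kappa)(h-\kappa+2)+(6-2n)\kappa(\kappa-1-2h)\\
&+(6-3n)(3h-\kappa),\\
p_1(\kappa)={}&-2n\kappa(\kappa-1)+(n^2-4)(2h-2\kappa+1)-(6-2n)\kappa+6-3n .
\end{align*}
With $\kappa^0=1-\frac n2$ and $\PP^2=h+\frac{n-2}4$, the first polynomial factors as
\begin{equation}\label{pfac}
p(\kappa)=\big((\kappa-\kappa^0)^2-(n-2)\PP^2\big)\big((\kappa-\kappa^0-1)^2-(n+2)\PP^2\big).
\end{equation}
Since $(\sqrt t\pm1/\sqrt t)^2=n\pm2$, its roots are the four values of $\kappa$ in (\ref{move}). This completes the proof of Lemma \ref{ind}.

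Now let $H=H(W)$ and $\Y=\Y_1^+$, so that $\PP^2$ is nilpotent. By (\ref{pfac}), the lowest order on $H$, and the order on each eigenvector, is $\kappa^0$ or $\kappa^0+1$. We may therefore take $\kappa=\kappa^0$ in (\ref{two}), allowing $\phi_0=0$. By (\ref{pfac}), both $p(\kappa^0)$ and $p(\kappa^0+1)$ are equal to $\PP^2$ times an invertible operator. A direct substitution gives
\[
p_1(\kappa^0)=2(n^2-4)\PP^2 .
\]
So (\ref{two}) yields first $\phi_0\PP^2=0$ and then $\phi_1\PP^2=0$. If $\PP^2$ were nonzero, its image would contain an eigenvector killed by both $\phi_0$ and $\phi_1$, which is impossible. Hence $\PP^2=0$ on $H$, as needed in Lemma \ref{scalar}.

\end{document}
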